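\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\alg}{\textsc{alg}}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\park}{\textsc{park}}

\title{\textbf{Online Deterministic Packet Routing on Arbitrary Networks\\ with Constant-Size Buffers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online throughput maximization in store-and-forward networks with bounded buffers. For constant buffer sizes and link capacities, polylogarithmic competitive ratios have been known only for special topologies: lines, rings, trees and grids of fixed dimension. We give a deterministic centralized algorithm that is $O(\log^2 n)$-competitive on \emph{every} $n$-node directed network of bounded degree. Links may have unit capacity, and buffers need only have a sufficiently large constant size. Buffers of size $3$ suffice for a ratio of $O(\log^3 n)$. The degrees may be arbitrary if the buffer of each node is proportional to its degree. The algorithm is nonpreemptive. On $d$-dimensional grids it improves the ratio $2^{O(d)}\log^d n$ of Even, Medina and Patt-Shamir to $d^{O(1)}\log^2 n$. With a constant speedup, its ratio is $O(\log n)$ on every bounded-degree network.

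We also show that centralized control is necessary: on some networks of degree $3$, every distributed algorithm, even a randomized and preemptive one, has ratio $\Omega(n^{1/6})$. Finally, with constant buffers and unbounded degrees, every deterministic nonpreemptive algorithm has a polynomial ratio.
\end{abstract}

\paragraph{Keywords.} Online Algorithms, Packet Routing, Bounded Buffers, Admission Control, General Networks

\section{Introduction}
Networks grow, but the memory of a router does not grow with them. Aiello, Kushilevitz, Ostrovsky and Ros\'en~\cite{AKOR} introduced the \emph{competitive network throughput model} to ask how well an arbitrary network can be operated when its buffers have a fixed size.

In this model an adversary injects packets over time, each with a source and a destination. In one step a link carries at most $c$ packets and a node stores at most $B$ packets. Packets that are neither forwarded nor stored are lost. An online algorithm tries to deliver as many packets as possible. It is compared with the best offline schedule that has the same links and the same buffers.

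The question was posed for arbitrary networks, but progress has come one topology at a time. Even, Medina and Patt-Shamir~\cite{EMP} obtained a deterministic ratio of $O(\log n)$ on the directed line and $2^{O(d)}\log^d n$ on directed $d$-dimensional grids. Their algorithm relies on the geometry of the grid. For general networks with constant $B$ and $c$, the best ratios known to us are polynomial, even for randomized centralized algorithms. We show that no geometry is needed.

\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|c|c|l|}
\hline
Ref. & Network & Comp.\ ratio & Det.? & Requirements and remarks\\
\hline\hline
\cite{AKK} & arbitrary, $m$ links & $\tilde\Theta(m)$ & yes & nearest-to-go, distributed\\
\cite{AZ} & line, ring, tree & $O(\log^2 n)$ & no & $B\ge2$, $c=1$\\
\cite{EM} & line & $O(\log n)$ & no & includes $B=c=1$\\
\cite{EMP} & line & $O(\log n)$ & yes & $5\le B,c\le O(\log n)$\\
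\cite{EMP} & $d$-dim.\ grid & $2^{O(d)}\log^d n$ & yes & $2^{d+1}<B,c\le O(\log n)$\\
\hline
Thm.~\ref{thm:main} & any, bounded degree & $O(\log^2 n)$ & yes & $B\ge B_0$, $c\ge1$\\
Thm.~\ref{thm:main} & any, bounded degree & $O(\log^3 n)$ & yes & $B\ge3$, $c\ge1$\\
Thm.~\ref{thm:log} & any, bounded degree & $O(\log n)$ & yes & $B\ge B_0$, $c\ge1$, constant speedup\\
Cor.~\ref{cor:uniform} & $d$-dim.\ grid & $d^{O(1)}\log^2 n$ & yes & $B\ge B_0$, $c\ge1$\\
\hline
\end{tabular}
\caption{\it Online algorithms for packet routing. $B_0$ is an absolute constant. The last four rows assume $c=O(B)$ and $B\le n^{O(1)}$.}
\label{tab}
\end{table}

\subsection{Our Results}
We allow any directed graph, with buffer sizes and link capacities that vary across the network. Let $N$ be the sum of all buffer sizes and link capacities. Let $\delta$ be the least positive integer such that, at every node, the total capacity of the incident links is at most $\delta$ times the buffer size.

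Our main result (Theorem~\ref{thm:main}) is a deterministic nonpreemptive algorithm with competitive ratio
\[
O(\delta^{7}\log^2 N),
\]
provided that every buffer holds at least $B_0$ packets, for an absolute constant $B_0$. If every buffer holds at least $3$ packets, the ratio is $O(\delta^6\log^3N)$. Both bounds hold against the fractional optimum. We have $\delta=O(1)$ when degrees and link capacities are bounded. We also have $\delta=O(1)$ for arbitrary degrees, if every unit of link capacity contributes one slot to the buffers at its two ends.

Table~\ref{tab} compares these bounds with earlier ones. On grids we improve on~\cite{EMP} in every dimension $d\ge3$ and match it for $d=2$. On the line the ratio of~\cite{EMP} remains better, although it requires $c\geq5$. Our ratio drops to $O(\log N)$ for $\delta=O(1)$ if the algorithm has a constant speedup, or if all simple paths have logarithmic length, as in a butterfly (Theorem~\ref{thm:log}).

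Two lower bounds explain the hypotheses. Distributed algorithms, which~\cite{EMP} raise as an open direction, cannot beat $\Omega(n^{1/6})$ on general networks of degree $3$ (Theorem~\ref{thm:dist}). For constant $B$ and $c$, deterministic nonpreemptive algorithms must lose a power of $\delta$ (Theorem~\ref{thm:deg}).

\subsection{Overview of Techniques}
Online path packing~\cite{AAP,BN} needs capacities of order $K=\log N$. For links we get such capacities by grouping time into phases of $\Theta(K)$ steps. This does not help with buffers, because a waiting packet occupies its slot throughout a phase. On grids, the remedy is to partition the space-time grid into tiles and let a packet use any part of its tile~\cite{KT,EM,EMP}. A directed graph need not have a useful partition: a packet may be unable to reach the rest of its tile, or to return from it.

\emph{All tiles at once.} We use no partition. Every connected set of $O(K)$ buffers is a tile, and admission control keeps the planned load of every tile below $K$ in every phase. For constant $\delta$ there are only $N^{O(1)}$ tiles, so imposing all these constraints together costs only a constant factor more than ordinary path packing.

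\emph{Parking by deferred acceptance.} The plans may still put too many packets in one buffer. We push the excess packets forward along their own routes, ahead of schedule. A push cannot be undone, so pushes made at different times could accumulate. We prevent this with one rule: \emph{a node keeps the packets that are planned to leave it last}. This is the deferred acceptance procedure of Gale and Shapley~\cite{GS}. It guarantees that all the nodes between the planned position of a packet and its actual position are full, at all times. Hence a connected region of full nodes contains the planned positions of all its occupants, and the tile constraints force the region to be small. Each phase then becomes a static routing problem with congestion and dilation $O(K)$. We solve it by the theorem of Leighton, Maggs and Rao~\cite{LMR}.

\emph{Slowing down the optimum.} Our packets travel more slowly than those of the optimum. Delaying packets of different ages can make them collide. We show that slowing each packet by a random factor increases the expected loads by only a harmonic sum. This is the source of the second logarithm.

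\subsection{Previous Work}
\emph{Distributed algorithms.} Aiello et al.~\cite{AKOR} showed that nearest-to-go is competitive on every network, and that greedy protocols have ratio $\Omega(\sqrt n)$ already on the line. Angelov, Khanna and Kunal~\cite{AKK} determined the ratio of nearest-to-go, up to logarithmic factors, on lines, grids and general networks. It is polynomial in all three cases. Balancing algorithms~\cite{ABS} work on general networks, but use larger buffers than the adversary.

\emph{Centralized algorithms.} Randomized polylogarithmic ratios for lines and related topologies were obtained in~\cite{AKK,AZ,EM}, and deterministic ones for lines and grids in~\cite{EM,EMP}. When both $B$ and $c$ are at least logarithmic, path packing in the space-time graph gives $O(\log n)$ directly~\cite{AAP,EM}. Offline, a constant approximation is known for the line when $B=\Theta(c)$~\cite{EMR}. The closest work to ours is~\cite{EMP}. Like it, we combine exponential prices with a separate admission test at the source, and we add the two losses rather than multiply them, as Kleinberg and Tardos did~\cite{KT}.

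\paragraph{Organization.} Section~\ref{sec:model} defines the problem and Section~\ref{sec:first} sets up the tools. The algorithm is presented in Section~\ref{sec:alg} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:ext} contains extensions and Section~\ref{sec:lb} the lower bounds.

\section{Model and Problem Statement}\label{sec:model}
We use the model of~\cite{EM,EMP}, with an arbitrary topology. The network is a directed graph $G=(V,E)$ with $n$ nodes and no loops. Node $v$ has a buffer of size $B_v$. In the upper bounds we replace a link of capacity $c$ by $c$ parallel links, so that all links have unit capacity. Let $\deg(v)$ count the links entering or leaving $v$. Then
\[
N=|E|+\sum_v B_v,\qquad \deg(v)\le\delta B_v\quad\text{for all }v .
\]

A \emph{request}, or packet, is a triple $(a,b,t)$. It appears at node $a$ in step $t$ and is destined for node $b$. We assume that $b\neq a$ and that $b$ is reachable from $a$. Any number of requests may appear in a step.

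In every step, a packet that is at its destination is delivered. Every other packet is forwarded over an outgoing link, stored, or dropped. A link forwards at most one packet per step, and that packet is at the head of the link in the next step. Node $v$ stores at most $B_v$ packets per step. A request is \emph{rejected} if it is dropped in the step in which it appears, and \emph{accepted} otherwise.

An algorithm is \emph{nonpreemptive} if it delivers all accepted packets. It is \emph{centralized} if its decisions may depend on all requests that have appeared so far. For a finite request sequence $R$, let $\alg(R)$ and $\opt(R)$ be the numbers of packets delivered by the algorithm and by the best offline schedule. The algorithm is \emph{$\rho$-competitive} if $\opt(R)\le\rho\cdot\alg(R)$ for all $R$. For randomized algorithms, $\alg(R)$ is an expectation.

\section{First Steps}\label{sec:first}
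Fix $K=\lceil\log_2N\rceil$. A \emph{simple path} repeats no node, and may consist of a single node. Erasing the loops of a walk gives a simple path that has the same endpoints and uses a subset of its links.

\subsection{Fractional Routing and Bounded Path Lengths}
The \emph{space-time graph} has a vertex $(v,t)$ for every node and step. It has an edge $(u,t)\to(v,t+1)$ of capacity $1$ for every link $u\to v$, and an edge $(v,t)\to(v,t+1)$ of capacity $B_v$ for every node. A \emph{fractional routing} gives each request $(a,b,t)$ at most one unit of flow, subject to these capacities. The flow runs along paths that start at $(a,t)$ and end at their first copy of $b$. Let $f^*(R)$ be the maximum total flow. Then $\opt(R)\le f^*(R)$.

The next lemma is a variant of lemmas in~\cite{AZ,EM}.

\begin{lemma}\label{lem:life}
Every $R$ has a fractional routing of value $f^*(R)/(\delta+2)$ in which all paths have at most $4N$ edges.
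\end{lemma}
\begin{proof}
Take an optimal fractional routing. Cut each path at the first multiple of $2N$ after its starting time, unless it has ended by then. At most $N$ flow is cut at any one time, and at most $(1+\delta)B_v$ of it is at node $v$. Let each cut path wait where it is for a number of steps that is uniform in $\{0,\dots,N-1\}$, splitting its flow accordingly. Then let it follow a simple path to its destination without waiting.

These continuations end before the next multiple of $2N$. They put at most $(1+\delta)B_v$ on a buffer edge of $v$, and at most $N\cdot\frac1N=1$ on a link edge. Dividing all flows by $\delta+2$ restores feasibility.
\end{proof}

\subsection{Bays and Tiles}
Let $s\ge3$ be a constant, fixed in Section~\ref{sec:static}, and assume $B_v\ge s$ for all $v$. Divide the buffer of $v$ into $\nu(v)=\lfloor B_v/s\rfloor\ge B_v/(2s)$ \emph{bays} of $s$ slots each. Attach each link incident to $v$ to one bay of $v$, as evenly as possible. A bay receives at most $2s\delta$ links.

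The \emph{bay graph} is an undirected graph on the bays. The bays of each node are joined in a path, and each link joins the two bays to which it is attached. All degrees in this graph are at most
\[
\Gamma=2s\delta+2=O(\delta).
\]
Since $B_v+\deg(v)\le2\delta B_v\le 2\Gamma\nu(v)$, in every fractional routing
\begin{equation}\label{eq:vertex}
\text{at most $2\Gamma\nu(v)$ flow enters $(v,t)$, and at most $2\Gamma\nu(v)$ flow leaves it.}
\end{equation}

\begin{definition}
A \emph{tile} is the set of bays visited by a walk in the bay graph that has at most $4K$ vertices, counted with repetition.
\end{definition}

\begin{proposition}\label{prop:tiles}
Every bay lies in at most $16K^2\Gamma^{4K}$ tiles. Every connected set of $m$ bays can be covered by at most $m/(2K)+1$ tiles.
\end{proposition}
\begin{proof}
To specify a walk through a given bay, choose its length, the position of that bay in it, and one of at most $\Gamma$ neighbors at each other position. For the second claim, traverse a spanning tree of the set by a walk with $2m-1$ vertices, and cut the walk into pieces of at most $4K$ vertices.
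\end{proof}

\subsection{Scheduling Short Paths}\label{sec:static}
We use the theorem of Leighton, Maggs and Rao in its version with bounded waiting times.

\begin{theorem}[\cite{LMR}; see {\cite[Section 4]{Rot}}]\label{thm:LMR}
There is an absolute integer constant $q$ with the following property. Consider paths in a directed multigraph, with loops allowed. Suppose that no path repeats an edge, each path has at most $D$ edges, and each edge lies on at most $C$ paths. Then one packet can be sent along each path within $q(C+D)$ steps, so that each edge is crossed by at most one packet per step, and consecutive crossings by the same packet are at most $q$ steps apart.
\end{theorem}

A packet may wait for any length of time before its first crossing. The references give a schedule with $O(1)$ crossings per edge and step, in which a packet that has started waits at most one step before each edge. Stretching time by a constant factor gives the form above.

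The algorithm has two variants, which differ only in their parameters and in the proof of the next lemma:
\begin{itemize}
\item the \emph{main variant} has $s=B_0=q+3$ and $\sigma=6q\Gamma$;
\item the \emph{small-buffer variant} has $s=3$ and $\sigma=9K$.
\end{itemize}
Let $W=\sigma K$. \emph{Phase} $\tau$ consists of the steps $\tau W,\dots,(\tau+1)W-1$.

\begin{lemma}\label{lem:static}
Consider simple paths in $G$, each with at most $3K$ links, such that each link lies on at most $3K$ of them. One packet can be sent along each path within $W$ steps, so that every node $v$ stores at most $(s-3)\nu(v)$ packets in transit at any time. A packet is \emph{in transit} if it has left its first node and has not reached its last.
\end{lemma}
\begin{proof}
In the small-buffer variant, choose starting times one path at a time, and let packets travel without stopping. At most $3K(3K-1)$ starting times cause a collision with an earlier path. So every packet can start by step $9K^2-3K$, counting from $0$, and finish within $9K^2=W$ steps.

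In the main variant, form a graph with one vertex and one loop for each bay. Replace each link of a path by the loop of the bay at its head. Since the paths are simple, no loop is repeated. Apply Theorem~\ref{thm:LMR} with $C=3K\Gamma$ and $D=3K$. Let a packet cross a link when its image crosses the corresponding loop. The schedule has length at most $6q\Gamma K=W$. At most one packet enters a bay per step, so link capacities are respected. A packet in transit leaves at most $q$ steps after entering, so at most $q=s-3$ such packets are stored per bay.
\end{proof}

\subsection{Itineraries}
Let $L=8N$.

\begin{definition}
An \emph{itinerary} for a request $(a,b,t)$ that appears in phase $\tau_0$ consists of the following, for some $\tau_1$ with $\tau_0<\tau_1\le\tau_0+L$.
\begin{enumerate}
\item A \emph{leg} $Q_\tau$ for each $\tau_0<\tau\le\tau_1$. A leg is a simple path in $G$ with at most $K$ links. The legs concatenate to a walk from $a$ to $b$ that visits $b$ only at its end. The last leg has at least one link.
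\item A \emph{post} $x_\tau$ for each $\tau_0<\tau<\tau_1$. This is a bay of the last node of $Q_\tau$.
\end{enumerate}
A \emph{resource} is a pair $(e,\tau)$ with $e$ a link, or a pair $(S,\tau)$ with $S$ a tile. The itinerary \emph{uses} $(e,\tau)$ if $e\in Q_\tau$, and it uses $(S,\tau)$ if $x_\tau\in S$.
\end{definition}

By Proposition~\ref{prop:tiles}, an itinerary uses at most $\mu=17LK^2\Gamma^{4K}$ resources. Since $N\le2^K$,
\begin{equation}\label{eq:gamma}
\gamma:=\big\lceil(1+\mu)^{1/K}\big\rceil=O(\Gamma^4)=O(\delta^4).
\end{equation}

\section{The Packet Routing Algorithm}\label{sec:alg}
Algorithm~\ref{alg:main} gives the outline. Each accepted packet receives an itinerary, which never changes. The packet waits at its source until the next phase. From then on it is \emph{active} until it is delivered. An active packet never ends a phase behind its itinerary, but it may be ahead of it.

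\begin{algorithm}[ht]
\caption{Phase $\tau$.}\label{alg:main}
\begin{algorithmic}[1]
\State Run $\park(\tau)$ to decide where each active packet will end the phase.
\State Run \textsc{move} to schedule these movements over the $W$ steps of the phase.
\For{each request $r=(a,b,t)$ of the phase, when it appears}
\If{$\nu(a)$ requests with source $a$ were already accepted in phases $\tau-1$ and $\tau$}
\State reject $r$\label{l:entry}
\ElsIf{every itinerary for $r$ has price at least $1$}
\State reject $r$\label{l:price}
\Else
\State accept $r$, assign it an itinerary of price less than $1$, and store it at $a$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Prices}
We use the exponential prices of~\cite{AAP,BN}. For a resource $z$, let $\load(z)$ be the number of itineraries assigned so far that use $z$. The \emph{price} of $z$ is
\[
y(z)=\big(\gamma^{\load(z)}-1\big)/\mu .
\]
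The price of an itinerary is the sum of the prices of the resources it uses.

\begin{lemma}\label{lem:price}
Every resource has load at most $K$. At the end of the input, $\sum_z y(z)\le2\gamma\cdot\alg(R)$, where $\alg(R)$ is the number of accepted requests.
\end{lemma}
\begin{proof}
A resource of load $K$ has price at least $1$, so it is not used again. Assigning an itinerary $I$ increases the sum of the prices by
$(\gamma-1)\sum_{z\in I}(y(z)+1/\mu)\le2\gamma$.
\end{proof}

\subsection{Procedure \park}
For an accepted packet $P$, let $w_0,\dots,w_{\ell}$ be the walk formed by its legs. Both the walk and its length $\ell$ depend on $P$. Let $i_P(\tau)$ be the total number of links in its legs up to and including phase $\tau$. Thus $w_{i_P(\tau)}$ is the planned position of $P$ at the end of phase $\tau$. For $j<\ell$, let $d_P(j)$ be the phase in which $P$ is planned to go from $w_j$ to $w_{j+1}$. By definition,
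\begin{equation}\label{eq:key}
d_P(j)>\tau\iff j\ge i_P(\tau).
\end{equation}

Each packet has a \emph{pointer} $j_P$, initially $0$, which never decreases. When $j_P<\ell$, the \emph{key} of $P$ is $d_P(j_P)$. Between calls to \park, node $v$ \emph{holds} at most $\nu(v)$ packets, all with $w_{j_P}=v$. It is \emph{full} if it holds exactly $\nu(v)$ packets. The call $\park(\tau)$ is a computation, made at the start of phase $\tau$, and has two stages.

\begin{enumerate}
\item Every packet accepted in phase $\tau-1$ becomes \emph{free}. Every held packet with key at most $\tau$ is released and becomes free. Each free packet $P$ sets $j_P\gets i_P(\tau)$.
\item While there is a free packet $P$, do the following. If $j_P=\ell$, then $P$ ceases to be free and will be delivered in this phase. Otherwise $P$ becomes held by $v=w_{j_P}$. If $v$ now holds $\nu(v)+1$ packets, it \emph{evicts} one with the smallest key. The evicted packet becomes free and increases its pointer by $1$.
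\end{enumerate}
The procedure terminates, since every eviction advances a pointer. By~\eqref{eq:key}, afterwards every active packet has $j_P\ge i_P(\tau)$. The following invariant is the reason for the eviction rule.

\begin{lemma}\label{lem:full}
After $\park(\tau)$, for every active packet $P$ and every $j$ with $i_P(\tau)\le j<j_P$, the node $w_j$ is full.
\end{lemma}
\begin{proof}
The pointer of $P$ moved beyond $j$ during some call $\park(\tau')$ with $\tau'\le\tau$. This did not happen in Stage~1, which sets the pointer to $i_P(\tau')\le j$. So $P$ was evicted from $v=w_j$ while its key was $d_P(j)$, and $d_P(j)>\tau$ by~\eqref{eq:key}. Immediately after that eviction,
\begin{center}
$v$ holds $\nu(v)$ packets, all with keys greater than $\tau$.
\end{center}
This remains true through $\park(\tau)$. Stage~1 of these calls releases only packets with keys at most $\tau$. When Stage~2 adds a packet to $v$, the node keeps the $\nu(v)$ largest keys.
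\end{proof}

A \emph{cluster} of phase $\tau$ is a connected component of the subgraph induced by the nodes that are full after $\park(\tau)$, ignoring link directions. An active packet \emph{belongs} to a cluster if it has a post $x_\tau$ and this post is a bay of a node of the cluster. Note that $P$ has a post $x_\tau$ exactly when $i_P(\tau)<\ell$, and then the post is at $w_{i_P(\tau)}$.

\begin{lemma}\label{lem:cluster}
Every cluster has at most $2K$ nodes, and at most $2K$ packets belong to it.
\end{lemma}
\begin{proof}
Suppose that the nodes of the cluster have $m$ bays in total, and that $p$ packets belong to it. The nodes are full, so they hold $m$ packets. If $P$ is one of these, then $w_{i_P(\tau)},\dots,w_{j_P}$ are all full by Lemma~\ref{lem:full}. They form a walk, so they all lie in this cluster, and $P$ belongs to it. Hence $m\le p$.

The $m$ bays are connected in the bay graph, so at most $m/(2K)+1$ tiles cover them. By Lemma~\ref{lem:price}, each tile contains the phase-$\tau$ posts of at most $K$ packets. Hence $p\le m/2+K$. The two inequalities give $m\le p\le2K$.
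\end{proof}

\subsection{Procedure \textsc{move}}
For each active packet $P$, take the part of its walk between the values of its pointer before and after $\park(\tau)$. Erase its loops, and call the resulting simple path $\pi_P$. Procedure \textsc{move} schedules the paths $\pi_P$ by Lemma~\ref{lem:static}.

\begin{lemma}\label{lem:feasible}
The algorithm respects all capacities and delivers every accepted packet.
\end{lemma}
\begin{proof}
We first check the hypotheses of Lemma~\ref{lem:static}. The old pointer of $P$ is at least $i_P(\tau-1)$. So every link of $\pi_P$ is a link $w_j\to w_{j+1}$ of one of two kinds.
\begin{enumerate}
\item[(a)] $j<i_P(\tau)$. Then the link lies on the leg $Q_\tau$ of $P$.
\item[(b)] $i_P(\tau)\le j<j_P$. By Lemma~\ref{lem:full}, the tail of the link then lies in the cluster to which $P$ belongs.
\end{enumerate}
The path $\pi_P$ has at most $K$ links of kind~(a). It is simple, so by Lemma~\ref{lem:cluster} it has at most $2K$ links of kind~(b). A given link is of kind~(a) for at most $K$ packets, by Lemma~\ref{lem:price}. It is of kind~(b) only for packets that belong to the cluster of its tail, and there are at most $2K$ of them. So Lemma~\ref{lem:static} applies. By induction on $\tau$, each active packet is at $w_{j_P}$ when the phase ends.

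A packet stored at $v$ during phase $\tau$ is in at least one of four groups:
\begin{itemize}
\item packets with source $v$ that were accepted in phase $\tau-1$ or $\tau$;
\item packets held by $v$ after $\park(\tau-1)$;
\item packets held by $v$ after $\park(\tau)$;
\item packets in transit.
\end{itemize}
Each of the first three groups has at most $\nu(v)$ packets. The last has at most $(s-3)\nu(v)$ at any time. The total is at most $s\nu(v)\le B_v$.

Finally, $j_P\ge i_P(\tau)$ implies that $P$ is delivered no later than the phase of its last leg.
\end{proof}

\section{Analysis of the Competitive Ratio}\label{sec:analysis}

\begin{theorem}\label{thm:main}
There is an absolute constant $B_0$ such that, on every directed network with $B_v\ge B_0$ for all $v$, Algorithm~\ref{alg:main} is deterministic and nonpreemptive, and satisfies
\[
f^*(R)\le O(\delta^7\log^2N)\cdot\alg(R)\qquad\text{for every }R .
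\]
If $B_v\ge3$ for all $v$, the same holds for the small-buffer variant with the factor $O(\delta^6\log^3N)$.
\end{theorem}

We first convert a fractional routing into weighted itineraries with small loads. We then use this conversion to bound the flow that the optimum can give to the rejected requests.

\subsection{Slowing Down the Optimum}
Let $h=1+\ln(\sigma L)$. In both variants $h=O(\log N)$, because $\delta\le N$.

\begin{lemma}\label{lem:slow}
Let $f$ be a fractional routing whose paths have at most $4N$ edges. There are nonnegative weights on the itineraries of the same requests, with total weight equal to the value of $f$, such that the itineraries using any one resource have total weight at most $\Lambda=32\,\Gamma Wh$.
\end{lemma}
\begin{proof}
We map each flow path to a random itinerary. An itinerary receives the flow of the path times its probability.

\emph{The random itinerary.} Let \emph{block} $\beta$ consist of the steps $\beta K,\dots,(\beta+1)K-1$. A phase consists of $\sigma$ blocks. Consider a flow path that starts in block $\beta_0$ of phase $\tau_0$, so that
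\begin{equation}\label{eq:block}
\sigma\tau_0\le\beta_0\le\sigma\tau_0+\sigma-1 .
\end{equation}
Its \emph{piece} $i$ is obtained by projecting to $G$ the edges that it takes in block $\beta_0+i$, and erasing loops. Each piece is a simple path with at most $K$ links. The pieces are numbered from $0$, and there are at most $4N$ of them.

Choose $\lambda$ uniformly in $[1,2)$. Make piece $i$ the leg of phase
\[
\varphi(i)=\tau_0+\lfloor\lambda(i+1)\rfloor .
\]
Then $\varphi(0)=\tau_0+1$, and consecutive values of $\varphi$ differ by $1$ or $2$. In a skipped phase, the leg is a single node. There are at most $8N=L$ legs. Choose each post uniformly among the bays of its node.

\emph{The probability of using a block in a phase.} For $\tau_0<\tau\le\tau_1$, call piece $i$ \emph{current} in phase $\tau$ if it is the last piece with $\varphi(i)\le\tau$. In that case $\tau\in\{\varphi(i),\varphi(i)+1\}$. This confines $\lambda(i+1)$ to an interval of length $2$, so it has probability at most $2/(i+1)$. It also implies $i+1\le\tau-\tau_0\le2(i+1)$. Put $g=\sigma\tau-(\beta_0+i)$. By~\eqref{eq:block},
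\[
1\le(\sigma-1)i+1\le g\le2\sigma(i+1)\le\sigma L .
\]
In particular $2/(i+1)\le4\sigma/g$. We conclude that, for every flow path,
\begin{equation}\label{eq:prob}
\Pr[\text{its piece in block $\sigma\tau-g$ is current in phase $\tau$}]\le
\begin{cases}4\sigma/g&\text{if }1\le g\le\sigma L,\\0&\text{otherwise.}\end{cases}
\end{equation}
The right side does not depend on when the path started, and its sum over all $g$ is at most $4\sigma h$.

\emph{Loads.} An itinerary uses $(e,\tau)$ only if its current piece contains $e$. At most $K$ flow crosses $e$ in each block. By~\eqref{eq:prob}, the weight on $(e,\tau)$ is at most $4\sigma hK=4Wh$.

The post $x_\tau$ is at node $v$ only if the current piece ends at $v$ and is not the last piece. If that piece is in block $\beta$, then the flow path enters $(v,(\beta+1)K)$. By~\eqref{eq:vertex}, at most $2\Gamma\nu(v)$ flow does so. A given bay of $v$ is chosen with probability $1/\nu(v)$, so it is the phase-$\tau$ post of weight at most $2\Gamma\cdot4\sigma h$. A tile has at most $4K$ bays, so the weight on $(S,\tau)$ is at most $32\,\Gamma Wh$.
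\end{proof}

\subsection{Rejected Requests}
Let $R_1$ and $R_2$ be the requests rejected in Lines~\ref{l:entry} and~\ref{l:price}, respectively.

\begin{lemma}\label{lem:R1}
$f^*(R_1)\le4\Gamma W\cdot\alg(R)$.
\end{lemma}
\begin{proof}
Suppose that $R_1$ contains a request with source $a$ in phase $\tau$. By~\eqref{eq:vertex}, at most $2\Gamma W\nu(a)$ flow originates at $a$ during this phase. Charge it evenly to the $\nu(a)$ requests accepted at $a$ in phases $\tau-1$ and $\tau$. Each accepted request is charged for at most two phases.
\end{proof}

\begin{lemma}\label{lem:R2}
$f^*(R_2)\le2\gamma(\delta+2)\Lambda\cdot\alg(R)$.
\end{lemma}
\begin{proof}
Apply Lemmas~\ref{lem:life} and~\ref{lem:slow} to $R_2$, and let $\omega(I)$ be the resulting weight of itinerary $I$. Prices never decrease, so under the final prices every itinerary of a request in $R_2$ costs at least $1$. Therefore
\[
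\frac{f^*(R_2)}{\delta+2}=\sum_I\omega(I)\le\sum_I\omega(I)\sum_{z\in I}y(z)\le\Lambda\sum_zy(z)\le2\gamma\Lambda\cdot\alg(R),
\]
where the last step is Lemma~\ref{lem:price}.
\end{proof}

\subsection{Putting Things Together}
By Lemma~\ref{lem:feasible}, the accepted packets are exactly the delivered ones. Each of them receives at most one unit of flow in a fractional routing. Hence
\begin{equation}\label{eq:final}
f^*(R)\le\alg(R)+f^*(R_1)+f^*(R_2)\le\big(1+4\Gamma W+2\gamma(\delta+2)\Lambda\big)\cdot\alg(R).
\end{equation}
By~\eqref{eq:gamma} and Lemma~\ref{lem:slow}, the factor is $O(\delta^6W\log N)$. In the main variant $W=O(\delta\log N)$, and in the small-buffer variant $W=O(\log^2N)$. This proves Theorem~\ref{thm:main}. \qed

\begin{remark}
For fixed $\delta$, the small-buffer variant takes time polynomial in $N$ per request and per phase. There are $N^{O(1)}$ tiles, and a cheapest itinerary can be found by dynamic programming over the phases. The main variant must also find the schedule of Theorem~\ref{thm:LMR}. We make no claim about its running time.
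\end{remark}

\section{Extensions}\label{sec:ext}
We first restate the result for uniform networks.

\begin{corollary}\label{cor:uniform}
Suppose that every node has at most $\Delta$ incident links, all links have capacity $c$, and all buffers have size $B$, where $B_0\le B\le n^{O(1)}$. Then there is a deterministic nonpreemptive algorithm with ratio $O(\lceil c/B\rceil\Delta^7\log^2n)$. For $d$-dimensional grids, directed or bidirected, with $c=O(B)$, the ratio is $O(d^7\log^2n)$.
\end{corollary}
\begin{proof}
Use only $\min\{B,c\}$ of the capacity of each link. This reduces $f^*$ by a factor of at most $\lceil c/B\rceil$. The remaining network has $\delta\le\Delta$ and $N\le n^{O(1)}$.
\end{proof}

An algorithm has \emph{speedup} $\sigma$ if it may perform $\sigma$ rounds of forwarding and storing in each step. Its buffers are unchanged, and the optimum still performs one round per step.

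\begin{theorem}\label{thm:log}
Suppose that $B_v\ge B_0$ for all $v$.
\begin{enumerate}
\item With speedup $O(\delta)$, the main variant is $O(\delta^6\log N)$-competitive.
\item If every simple directed path has at most $D$ links, there is a deterministic nonpreemptive $O(\delta^6(D+\log N))$-competitive algorithm without speedup.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first part, run the main variant with speedup $\sigma$ and rounds in place of steps. A phase then lasts $K$ steps of the optimum. For the second part, run it with $K=\max\{D,\lceil\log_2N\rceil\}$. The estimate~\eqref{eq:gamma} and Section~\ref{sec:alg} require only $K\ge\log_2N$.

In both cases, the part of a flow path that lies in phase $\tau$ has at most $K$ links after its loops are erased. Make it the leg of phase $\tau+1$, and choose the posts uniformly. A link resource then carries weight at most $W$. By~\eqref{eq:vertex}, a tile resource carries weight at most $8\Gamma K$. So Lemma~\ref{lem:slow} holds with $\Lambda=O(\delta K)$, and~\eqref{eq:final} gives the ratio $O(\delta^6K)$.
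\end{proof}

\begin{remark}
All these bounds also hold if each request prescribes a simple path that both the algorithm and the optimum must follow. Allow only itineraries along that path, and use the rest of that path as the continuation in Lemma~\ref{lem:life}. Procedures \park\ and \textsc{move} never take a packet off the walk of its itinerary.
\end{remark}

\section{Lower Bounds}\label{sec:lb}
In this section all buffers have size $B\ge1$ and all links have capacity $c\ge1$. Hidden constants may depend on $B$ and $c$.

\subsection{Distributed Algorithms}
Call an algorithm \emph{distributed} if the action of node $v$ in step $t$ depends only on the network, on shared random bits, and on the requests $(a,b,t')$ with $t'+\mathrm{dist}(a,v)\le t$. Distances ignore link directions. This allows control messages of any size in both directions of every link.

The proof hides one useful destination among several overloaded ones, in the spirit of the lower bound of Awerbuch, Hajiaghayi, Kleinberg and Leighton for client--server systems~\cite{AHKL}. Here we must also account for communication and for storage in the network.

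\begin{theorem}\label{thm:dist}
For infinitely many $n$ there is an $n$-node network of maximum degree $3$ on which every randomized preemptive distributed algorithm has competitive ratio $\Omega(n^{1/6})$.
\end{theorem}
\begin{proof}
Let $k\ge4$ be a power of $2$ and let $m=k^3$. The network has $m$ sources and $m$ destinations. From each source, a private path of $m$ links leads to the root of a complete binary out-tree with $m$ leaves. Each destination is entered by one link, from the root of a complete binary in-tree with $m$ leaves. Leaf $j$ of the $i$th out-tree is identified with leaf $i$ of the $j$th in-tree. Both $n$ and $N$ are $\Theta(m^2)$, so $k=\Theta(n^{1/6})$.

The input has $k$ independent epochs of $m$ steps each. For each epoch choose a uniformly random set $H$ of $k$ \emph{hot} destinations. For each source $i$, independently choose a uniformly random \emph{private} destination $p_i\notin H$. In every step of the epoch, source $i$ receives one request for each destination in $H\cup\{p_i\}$, in a fixed order of the destinations.

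The expected number of distinct private destinations in an epoch is at least $(1-1/e)(m-k)\ge m/2$. Pick one source for each of them and forward its private packets without waiting. The paths used in one epoch are disjoint. Each link is at a fixed distance from the sources, so packets injected at different times never meet. Thus $\mathbb E[\opt]\ge km^2/2$.

Now consider the algorithm. Call a packet \emph{kept} if its source has not dropped it by the end of its epoch. A source keeps at most $cm+B$ packets of an epoch. Different sources are more than $m$ links apart. So the set of packets kept by source $i$ is determined by the random bits, the earlier epochs, and the set $H\cup\{p_i\}$. Given these, $p_i$ is uniform in that set. The expected number of private packets delivered is therefore at most $km(cm+B)/(k+1)=O(m^2)$.

The hot packets of an epoch have only $k$ destinations. So at most $k\cdot c\cdot km$ of them are delivered by time $km$, which gives $ck^3m=cm^2$ over all epochs. At most $N$ packets are in the network at time $km$, when the input has ended. Hence $\mathbb E[\alg]=O(m^2)$, and some input has ratio $\Omega(k)$.
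\end{proof}

\subsection{Large Degrees}
The next proof uses requests at geometrically decreasing time scales, in the manner of lower bounds for call admission~\cite{AAP}.

\begin{theorem}\label{thm:deg}
For infinitely many $n$ there is an $n$-node network with $\delta=\Theta(n)$ on which every deterministic nonpreemptive algorithm has competitive ratio $\Omega\big(n^{1/(2(B+1)^2)}\big)$.
\end{theorem}
\begin{proof}
Let $\rho\ge2$ be an integer, $r=B\rho^{B+1}$, and $k=3r(B+1)(B+c)\rho^{B+1}$. Take a set $U$ of $k^{B+1}$ sources. For each \emph{level} $i=0,\dots,B$, partition $U$ into $k^i$ groups of size $s_i=k^{B+1-i}$. Each group has its own gate and its own destination. Every member of the group has a link to the gate, and the gate has a link to the destination. Thus $n=\Theta(\rho^{2(B+1)^2})$, and the gate of level $0$ makes $\delta=\Theta(n)$.

The adversary works in stages $i=0,\dots,B$, starting with $X_0=U$. Stage $i$ has up to $r$ rounds of $s_i$ steps each. In the first step of a round, every node of $X_i$ receives one request for the destination of its level-$i$ group. The round is \emph{good} if the algorithm accepts at least $|X_i|/\rho$ of these requests. In that case let $t_i$ be this first step, and let $X_{i+1}$ be the set of nodes that accepted. The stage then stops, and the next one begins in step $t_i+1$. If a stage has $r$ rounds and none is good, the input ends.

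Suppose that every stage has a good round. Then $|X_{B+1}|\ge(k/\rho)^{B+1}$. Each node of $X_{B+1}$ accepted a packet at each of the times $t_0,\dots,t_B$. It can store only $B$ packets, so it forwarded one of them by step $t_B$. The interval $[t_j,t_B]$ has at most $1+r\sum_{i=j+1}^{B}s_i\le2rk^{B-j}$ steps. An accepted packet can only be forwarded to its own gate, and a gate can take in at most $(B+c)T$ packets in $T$ steps without dropping one. So at most $2r(B+c)k^B$ packets of level $j$ leave their sources during $[t_j,t_B]$. Summing over $j$ gives
\[
(k/\rho)^{B+1}\le2r(B+1)(B+c)k^B,
\]
which contradicts the choice of $k$.

Hence some stage $i\le B$ has $r$ rounds that are not good. Let $Z$ be the total number of requests in rounds that are not good, over all stages. Then $Z\ge r|X_i|\ge r|U|/\rho^B=B\rho|U|$. The optimum delivers all $Z$ of them, by sending one packet per step from each group during each such round. The algorithm accepts at most $Z/\rho$ of them, and at most $B|U|\le Z/\rho$ requests in the good rounds. Its ratio is at least $\rho/2$.
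\end{proof}

\section{Conclusion}
Constant-size buffers suffice for a deterministic polylogarithmic competitive ratio on every network of bounded degree. On general networks this can be achieved by a centralized algorithm and cannot be achieved by a distributed one.

We have not proved a matching lower bound. One logarithm in Theorem~\ref{thm:main} comes only from Lemma~\ref{lem:slow}, and we do not know whether another algorithm can avoid it without speedup. We also leave open the case of buffers of size $1$ or $2$, and whether randomization or preemption can remove the polynomial dependence on $\delta$.

\begin{thebibliography}{99}\small
\bibitem{AKOR} W.~Aiello, E.~Kushilevitz, R.~Ostrovsky, and A.~Ros\'en. Dynamic routing on networks with fixed-size buffers. In \emph{SODA}, pages 771--780, 2003.
\bibitem{AKK} S.~Angelov, S.~Khanna, and K.~Kunal. The network as a storage device: Dynamic routing with bounded buffers. \emph{Algorithmica}, 55(1):71--94, 2009.
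\bibitem{AAP} B.~Awerbuch, Y.~Azar, and S.~Plotkin. Throughput-competitive on-line routing. In \emph{FOCS}, 1993.
\bibitem{ABS} B.~Awerbuch, A.~Brinkmann, and C.~Scheideler. Anycasting in adversarial systems: Routing and admission control. In \emph{ICALP}, 2003.
\bibitem{AHKL} B.~Awerbuch, M.~T. Hajiaghayi, R.~Kleinberg, and T.~Leighton. Online client-server load balancing without global information. In \emph{SODA}, 2005.
\bibitem{AZ} Y.~Azar and R.~Zachut. Packet routing and information gathering in lines, rings and trees. In \emph{ESA}, 2005.
\bibitem{BN} N.~Buchbinder and J.~Naor. Improved bounds for online routing and packing via a primal-dual approach. In \emph{FOCS}, 2006.
\bibitem{EM} G.~Even and M.~Medina. Online packet-routing in grids with bounded buffers. arXiv:1407.4498, 2014.
\bibitem{EMP} G.~Even, M.~Medina, and B.~Patt-Shamir. Better online deterministic packet routing on grids. arXiv:1501.06140, 2015.
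\bibitem{EMR} G.~Even, M.~Medina, and A.~Ros\'en. A constant approximation algorithm for scheduling packets on line networks. In \emph{ESA}, 2016. arXiv:1602.06174.
\bibitem{GS} D.~Gale and L.~S. Shapley. College admissions and the stability of marriage. \emph{American Mathematical Monthly}, 69(1):9--15, 1962.
\bibitem{KT} J.~Kleinberg and \'E.~Tardos. Disjoint paths in densely embedded graphs. In \emph{FOCS}, 1995.
\bibitem{LMR} F.~T. Leighton, B.~M. Maggs, and S.~B. Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. \emph{Combinatorica}, 14(2):167--186, 1994.
\bibitem{Rot} T.~Rothvo{\ss}. A simpler proof for $O(\text{congestion}+\text{dilation})$ packet routing. In \emph{IPCO}, 2013. arXiv:1206.3718.
\end{thebibliography}
\end{document}
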